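\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tp}{^{\top}}
\title{Extending the Equivalence of Augmentation and\\
Optimization to General Integer Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
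\normalsize
An augmentation oracle receives a feasible solution and a linear objective,
and returns some better solution if there is one. For $0/1$ programs, such
an oracle is known to yield a polynomial-time optimization algorithm. For
general integer programs, the known polynomial bounds use stronger oracles,
such as directed or Graver-best augmentation. We prove that the ordinary
augmentation oracle for a matrix $A$ suffices to solve every integer or
mixed-integer program over $Ax=b$, $x\ge0$ in deterministic polynomial time.

Consequently, optimization, augmentation, optimality testing, and primal
separation are equivalent on every class of bounded integer programs that
is closed under tightening variable bounds. If the oracle is available for
only one right-hand side, we solve the integer program from a feasible point
in time $2^{O(\sqrt n\log n)}$ times a polynomial, where $n$ is the number
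of variables.

A local solver, driven by a concave potential, either minimizes a positive
objective or finds a lattice vector that is short modulo a given subspace.
We collect these vectors in a chain of subspaces, and LP duality attaches an
objective to each member so that its optimum starts the solver for the next.
Scaling the lattice keeps the chain strictly decreasing. Each subspace only
grows during the computation, which limits the number of restarts to $n^2$
per scale.
\end{abstract}
\clearpage

\section{Introduction}
For a set $X\subseteq\{0,1\}^n$, the theorem of Gr\"otschel and
Lov\'asz~\cite{GL95} and of Schulz, Weismantel, and Ziegler~\cite{SWZ95}
reduces linear optimization over $X$ to \emph{augmentation}, the task of
replacing a nonoptimal solution by an arbitrary better one. The reduction
starts from any point of $X$ and takes polynomial time, however small the
individual improvements are. We prove such a reduction for integer variables
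of arbitrary range.

The programs in question have the form
\begin{equation}\label{eq:problem}
 \min\{c\tp x:x\in F\},\qquad
 F=\{x\in\R^n:Ax=b,\ x\ge0,\ x_I\in\Z^I\},
\end{equation}
with $A\in\Z^{m\times n}$, $b\in\Z^m$, $c\in\Z^n$, and
$I\subseteq\{1,\dots,n\}$. The program is \emph{pure} if $I$ contains every
index. Let $L$ denote the binary length of the input, including a feasible
point when one is supplied, and put
\[
 \Lambda=\{z\in\R^n:Az=0,\ z_I\in\Z^I\}.
\]
An \emph{augmentation oracle for $A$} receives rational vectors $g$ and
$x\ge0$ with $x_I$ integral. It returns some $z\in\Lambda$ with $x+z\ge0$
and $g\tp z<0$, or reports that none exists. For pure programs this is the
definition of De Loera, Hemmecke, Onn, and
Weismantel~\cite[Section~3]{DHOW08}.

Schulz and Weismantel~\cite{SW02} obtained a polynomial algorithm for
general integer programs from a \emph{directed} augmentation oracle, which
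must handle separate prices on the positive and negative parts of $z$; see
also~\cite[Proposition~3.1]{DHOW08}. To our knowledge, it has remained open
since their work whether the ordinary oracle is enough, and the bounds
known for it are pseudopolynomial. We show that it is enough.

\begin{theorem}\label{thm:main}
Given an augmentation oracle for $A$, a deterministic algorithm finds an
optimal solution of~\eqref{eq:problem}, or reports infeasibility or
unboundedness, in time $\poly(L)$. If a point of $F$ is supplied, then every
query amounts to augmentation over a set $\{y\in F:y\ge\ell\}$ with
$\ell\ge0$.
\end{theorem}

Thus the oracle is needed only for the given program and for subproblems of
the kind that arise in branch-and-bound. The theorems of~\cite{SWZ95,SW02}
use their oracles on a single feasible set. Under that restriction we do not
reach polynomial time, but we obtain a subexponential bound and reduce the
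remaining question to lattice approximation.

\begin{theorem}\label{thm:single}
Suppose that~\eqref{eq:problem} is pure, that a point of $F$ is supplied, and
that the augmentation oracle may be queried only at points of $F$. Then the
program can be solved deterministically in time
$2^{O(\sqrt n\log n)}\poly(L)$. With an additional oracle that approximates
shortest lattice vectors within a factor $\gamma$, the time is
$\poly(L,\gamma)$.
\end{theorem}

\paragraph{Equivalent problems.}
For $0/1$ polytopes, optimization is also equivalent to testing optimality
and to primal separation~\cite{Schulz09,ERV03}. Theorem~\ref{thm:main}
carries these equivalences over to all classes of bounded integer programs
that are closed under tightening bounds (Corollary~\ref{cor:equiv}). For
pure programs, the number of oracle calls can moreover be made independent
of $b$ and $c$ (Corollary~\ref{cor:calls}).

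\paragraph{Organization.}
Section~\ref{sec:tools} reduces the problem to positive costs and a known
feasible point. The local solver is in Section~\ref{sec:local}. In
Section~\ref{sec:chain} we run it along a chain of subspaces and deduce
Theorem~\ref{thm:main}. The two corollaries and Theorem~\ref{thm:single}
are proved in Section~\ref{sec:consequences}, and
Section~\ref{sec:discussion} states what remains open.

\subsection{Technical overview}
Two distinct $0/1$ vectors differ in some coordinate by its entire range, so
every augmentation is a long step. In a general integer program the oracle
can return steps that are exponentially short compared with the feasible
region. We detect the directions of such steps and prevent the oracle from
using them again.

\paragraph{Optimizing modulo a subspace.}
Let $w>0$ be an objective and let $S$ be a subspace of unwanted directions.
Suppose that the current point is exactly optimal for some objective that
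agrees with $w$ on $S$. A parametric search moves to another point of this
kind, and no such move lies in $S$. We choose the moves by linearizing a
concave quadratic perturbation of $w$. By concavity, each move lowers the
potential in proportion to its squared distance from $S$. So either we reach
the minimum of $w$ after polynomially many moves, or we meet a lattice vector
that lies outside $S$ but very close to it.

\paragraph{From one subspace to a chain.}
The local solver needs a starting point that is already optimal along $S$.
We obtain it from another call, with a smaller subspace. Fix a feasible
point $a$. For each subspace $S$, consider the points of the LP relaxation
in $a+S$ that cost no more than $a$. Duality for this slice gives a positive
objective that is proportional to $c$ on $S$ and measures lengths relative
to the slice. The short vectors found so far for this slice span the next
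subspace of the chain.

Two facts make the recursion polynomial. First, a subspace spanned by its own
short vectors allows rounding inside its slice. Unless $a$ is optimal in the
slice, this produces an improving step $2z$ with $z\in\Lambda$. We exclude
such steps by first optimizing over a translate of $2\Lambda$, so the chain
decreases strictly. Second, since $a$ is fixed, enlarging a subspace enlarges
its slice, and vectors that were short stay short. No information is lost at
a restart, and the sum of the dimensions measures progress.

\subsection{Related work}
The closest results are the $0/1$ theorem~\cite{GL95,SWZ95} and the
directed-augmentation theorem~\cite{SW02}. The scaling methods behind them
are studied further in~\cite{LPPP18}. Orlin, Punnen, and Schulz~\cite{OPS09}
generalized the $0/1$ theorem in another way, through an oracle that
reoptimizes after a unit change of one cost coefficient. Polynomial bounds
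also hold when each step is at least as good as the best multiple of a Graver
basis element~\cite{HOW11,DHL15}. Kouteck\'y, Levin, and Onn~\cite{KLO18}
made that reduction strongly polynomial. Each of these results for general
integer variables demands more of its oracle than an arbitrary improvement.

With the ordinary oracle, optimization is polynomial when the ranges of the
variables are written in unary~\cite{Onn07}. The algorithms of
Chubanov~\cite{Chubanov21}, for verification oracles, and of Del Pia and
Michini~\cite{DM22}, for lattice polytopes, also depend polynomially on the
ranges and not on their logarithms. Without any oracle, a recent preprint of
Luo~\cite{Luo26} solves integer programs in time $2^{O(n)}\poly(L)$.

Several ingredients of our proof are classical. The parametric move is the
shadow-vertex step of Gass and Saaty~\cite{GS55}; a related use of oracles to
traverse the normal fan appears in~\cite{Chubanov21}. Halving a parameter that
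controls the gain per step is the principle of geometric scaling~\cite{SW02}.
The rounding argument follows Lenstra~\cite{Lenstra83} and
Babai~\cite{Babai86}. Passing from $2\Lambda$ to $\Lambda$ is scaling in the
sense of Edmonds and Karp~\cite{EK72} and Hochbaum and
Shanthikumar~\cite{HS90}. For the Euclidean closest vector problem, Dadush
and Bonifas~\cite{DB15} proved a statement of the same flavor as ours: a
randomized path crosses only polynomially many Voronoi cells.

\section{Algorithmic tools and preprocessing}\label{sec:tools}
Inequalities and absolute values of vectors are coordinatewise. All subspaces
are rational. As usual, an oracle answer is rational and has encoding length
polynomial in that of $A$ and the query. We rely on the following results.
Only the first is needed for Theorem~\ref{thm:main}.
\begin{enumerate}[label=(\roman*)]
\item Linear programs, and systems of linear equations in integer unknowns,
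are solvable in polynomial time~\cite{Schrijver86}. For a feasible LP in
standard form one obtains an optimal vertex and an optimal dual solution, or
an improving ray. A finite optimal value has encoding length bounded by a
fixed polynomial in that of the data.
\item Linear optimization over a rational polytope reduces in polynomial
time to separation, given a bound on the encoding length of each of its
defining inequalities~\cite[Theorem~6.4.9]{GLS88}.
\item Suppose that a pure program~\eqref{eq:problem} has an optimum and that
all subdeterminants of $A$ have absolute value at most $D\ge1$. Then every
optimum of the LP relaxation is within $\ell_\infty$ distance $nD$ of an
integer optimum~\cite{CGST86}.
\item Given $c\in\Q^n$ and an integer $T\ge2$, one can compute in polynomial
time a vector $\bar c\in\Z^n$ of encoding length $\poly(n,\log T)$ such that
$\bar c\tp z$ and $c\tp z$ have the same sign for all $z\in\Z^n$ with
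$\norm z_1<T$~\cite{FT87}.
\item For every $k\ge2$, a shortest nonzero vector of a rational lattice of
rank at most $n$ can be approximated within a factor $k^{O(1+n/k)}$ in
deterministic time $k^{O(k)}$ times a polynomial~\cite{Schnorr87}.
\end{enumerate}

\subsection{Basic points}
Fix an integer $D\ge1$ bounding the absolute values of all subdeterminants
of $A$. By Hadamard's inequality, we can choose $\log D$ polynomial in the
encoding length of $A$. The \emph{fiber} of $x\in F$ is the polyhedron
$\{y\ge0:Ay=b,\ y_I=x_I\}$, and $x$ is \emph{basic} if it is a vertex of its
fiber. Given $x\in F$ and $g\ge0$, one LP finds a basic point $y$ in the same
fiber with $g\tp y\le g\tp x$. In a pure program all feasible points are basic.

Call a set $X\subseteq\Q^n_{\ge0}$ \emph{$D$-discrete} if for each $x\in X$
there is a positive integer $d(x)\le D$ with $d(x)x\in\Z^n$. By Cramer's
rule, the basic points form a $D$-discrete set. If $g>0$, each sublevel set of
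$g$ in a $D$-discrete set is finite, and its points have encoding length
polynomial in $\log D$ and the encodings of $g$ and the level.

An \emph{augmentation oracle for $X$} receives $x\in X$ and a rational $g>0$.
It returns $y\in X$ with $g\tp y<g\tp x$, or reports that $x$ minimizes $g$
over $X$.

\subsection{Unboundedness and positive costs}\label{sec:positive}
Suppose that a rational point $x^0\in F$ is known. If the LP relaxation is
unbounded, an improving ray, scaled to be integral, shows
that~\eqref{eq:problem} is unbounded. Otherwise LP duality gives $\pi$ with
$c-A\tp\pi\ge0$. Replacing $c$ by a positive multiple of this vector, we may
assume that $c\in\Z^n_{\ge0}$.

There is an optimal solution $x^*$ with
\begin{equation}\label{eq:R}
 \norm{x^*}_1\le R:=nD(\norm b_1+n).
\end{equation}
Indeed, every $x\in F$ equals $v+\sum_{j\le n}\mu_jd^j$, where $v$ is a
convex combination of vertices of the relaxation, $\mu_j\ge0$, and the $d^j$
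are integral recession directions with entries at most $D$. Subtracting
$\sum_j\lfloor\mu_j\rfloor d^j$ preserves feasibility, does not increase the
cost, and leaves a point of $\ell_1$ norm at most $R$. The feasible points of
such norm form a compact set.

Now put $c'=(D^2R+1)c+\one$, and let $y$ be a basic point minimizing $c'$
over $F$. Then
\[
 0\le(D^2R+1)(c\tp y-c\tp x^*)\le\norm{x^*}_1-\norm y_1\le R.
\]
The value $c\tp x^*$ is also attained at a basic point, so $c\tp y-c\tp x^*$
is zero or at least $1/D^2$. Hence it is zero, and $y$ is optimal for $c$
with $\norm y_1\le R$. We may therefore assume that
\begin{equation}\label{eq:positive}
 c\in\Z^n,\qquad c\ge\one,
\end{equation}
provided that we compute a basic optimum.

\subsection{Feasibility}\label{sec:feasible}
A feasible point can be found with $n$ optimizations, by a standard argument.
Eliminate the continuous variables from $Ax=b$ and solve the remaining
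equations in integers. This proves infeasibility or gives a solution $x$ with
$x_I$ integral. Choose a positive integer $K$ with $x\ge-K\one$. For
$0\le i\le n$, let $F^i$ be obtained from $F$ by relaxing the lower bounds of
the last $n-i$ variables to $-K$. Then $x\in F^0$ and $F=F^n\subseteq F^i$.

Given a point of $F^{i-1}$, maximize $x_i$ over $F^{i-1}$. After an integral
translation, this is an instance of~\eqref{eq:problem} with the same matrix
and a known feasible point. A negative maximum proves $F=\varnothing$. A
nonnegative maximum is attained in $F^i$. If $x_i$ is unbounded, adding $K$
times an integral improving ray leads into $F^i$. By~\eqref{eq:R}, the points
have polynomial encoding length throughout.

It remains to find a basic optimum under~\eqref{eq:positive}, given
$x^0\in F$.

\section{A local solver modulo a subspace}\label{sec:local}
Let $X$ be a $D$-discrete set with an augmentation oracle. For $w>0$ and a
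subspace $S$, define the seminorm
\[
 \norm v_{w,S}=\min_{t\in S}\norm{\operatorname{diag}(w)(v-t)}_2.
\]
Two vectors $p,w$ are \emph{aligned on $S$} if $p-\lambda w\in S^\perp$ for
some $\lambda>0$. This is an equivalence relation. Its classes are closed
under addition and positive scaling, and alignment on $S$ implies alignment
on every subspace of $S$.

\begin{proposition}[Local solver]\label{prop:local}
Let $S$ be a subspace, let $w\in\Q^n_{>0}$ and $p\in\Q^n_{\ge0}$ be aligned
on $S$, and let $\delta\in(0,1)$ be rational. Suppose that we are given a
minimizer $x$ of $p$ over $X$ with $w\tp x\le1$. Then we can compute one of
the following:
\begin{enumerate}[label=(\alph*)]
\item a minimizer of $w$ over $X$;
\item a difference $z$ of two points of $\{y\in X:w\tp y\le3\}$ such that
$z\notin S$ and $\norm z_{w,S}\le\delta$.
\end{enumerate}
The time is polynomial in $1/\delta$, $\log D$, and the encoding lengths of
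$S,w,p,x,\delta$.
\end{proposition}

\paragraph{Parametric moves.}
The solver always holds a point together with an objective that this point
minimizes. The next lemma updates both.

\begin{lemma}[Pivot]\label{lem:pivot}
Let $x$ minimize $p\in\Z^n_{\ge0}$ over $X$, and let $g\in\Z^n_{>0}$. In
polynomial time we can either certify that $x$ minimizes $g$, or find
$y\in X$ and integers $\alpha>0$, $\beta\ge0$ such that $g\tp y<g\tp x$, the
point $y$ minimizes $p'=\alpha p+\beta g$ over $X$, and
\begin{equation}\label{eq:growth}
 \norm{p'}_\infty\le2D^2\norm{y-x}_1\norm g_\infty\norm p_\infty.
\end{equation}
\end{lemma}
\begin{proof}
Let $Y=\{y\in X:g\tp y<g\tp x\}$, a finite set. One query shows that $Y$ is
empty or returns some $y\in Y$. For $y\in Y$ put
\[
 \rho(y)=\frac{p\tp(y-x)}{g\tp(x-y)}\ge0,\qquad \rho^*=\min_{y\in Y}\rho(y).
\]
Each $\rho(y)$ is a fraction with denominator at most $B=D^2g\tp x$, so
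distinct values differ by at least $1/B^2$. For $t\ge0$, a point $y'\in X$ is
better than $x$ for the objective $p+tg$ exactly when $y'\in Y$ and
$\rho(y')<t$.

Maintain a point $y\in Y$ and a number $t_0\le\rho^*$, initially $t_0=0$.
While $\rho(y)-t_0\ge1/B^2$, query the oracle at $x$ with $p+tg$, where
$t=(t_0+\rho(y))/2>0$. If it returns a point, replace $y$ by that point.
Otherwise set $t_0=t$. Either outcome at least halves $\rho(y)-t_0$, so after
polynomially many queries $\rho(y)=\rho^*$.

Now $x$ minimizes $p+\rho^*g$, and $y$ has the same value. With
$d=d(x)d(y)$, take $\alpha=d\,g\tp(x-y)$ and $\beta=d\,p\tp(y-x)$. These are
integers with $\beta/\alpha=\rho^*$, and~\eqref{eq:growth} follows.
\end{proof}

\paragraph{A concave potential.}
Let $W=\operatorname{diag}(w)$, let $\Pi$ be the orthogonal projector onto
$(WS)^\perp$, and put $M=W\Pi W$. The matrix $M$ is rational, its columns lie
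in $S^\perp$, and $v\tp Mv=\norm v_{w,S}^2$. For $u,v\ge0$,
\begin{equation}\label{eq:bilinear}
 |u\tp Mv|\le\norm{Wu}_2\norm{Wv}_2\le(w\tp u)(w\tp v).
\end{equation}
For $0<\theta\le1/16$ define
\[
 f_\theta(x)=w\tp x-\tfrac\theta2\,x\tp Mx,\qquad g_\theta(x)=w-\theta Mx.
\]
The vector $g_\theta(x)$ is aligned with $w$ on $S$, and
\begin{equation}\label{eq:concave}
 f_\theta(x+z)=f_\theta(x)+g_\theta(x)\tp z-\tfrac\theta2\norm z_{w,S}^2.
\end{equation}
Taking $u$ to be a unit coordinate vector in~\eqref{eq:bilinear} gives
\begin{equation}\label{eq:sandwich}
 0<(1-3\theta)w\le g_\theta(x)\le(1+3\theta)w
 \qquad\text{if }x\ge0\text{ and }w\tp x\le3.
\end{equation}

\paragraph{The phases.}
Scale $p$ to be integral, and let $E$ be a common denominator of the entries
of $w$. The solver runs phases with $\theta=1/16,1/32,\dots$. In a phase it
repeatedly applies Lemma~\ref{lem:pivot} to the current pair $(x,p)$, with
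$g$ obtained from $g_\theta(x)$ by clearing denominators. If $x$ minimizes
$g$, the phase ends. Otherwise let $z=y-x$. If $\norm z_{w,S}\le\delta$, the
solver returns $z$. If not, it replaces $(x,p)$ by $(y,p')$. After the first
phase with $8\theta<1/(ED^2)$, it returns $x$.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
At all times $x$ minimizes $p$, and $p$ is nonnegative and aligned with $w$
on $S$. Each step $z$ has $g\tp z<0\le p\tp z$. Since $p$ and $g$ are aligned
on $S$, this forces $z\notin S$.

Let $\omega=\min_{y\in X}w\tp y$, so that $0\le\omega\le1$. We prove by
induction that each phase starts with
\begin{equation}\label{eq:phase}
 w\tp x\le\omega+16\theta.
\end{equation}
For $\theta=1/16$ this holds by hypothesis. Consider a phase that starts
with~\eqref{eq:phase}. By~\eqref{eq:concave} the potential decreases at every
step, so it never exceeds $\omega+16\theta\le2$.

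We claim that all points of the phase have $w$-value at most $3$. This is
true at the start. If it is true for $x$, then $g\tp y<g\tp x$
and~\eqref{eq:sandwich} give $w\tp y\le3(1+3\theta)/(1-3\theta)<5$.
Using~\eqref{eq:bilinear}, we get
\[
 w\tp y\le f_\theta(y)+\tfrac\theta2(w\tp y)^2\le2+\tfrac{25}{32}<3.
\]
This proves the claim. In particular, every $g$ passed to
Lemma~\ref{lem:pivot} is positive, and a returned vector $z$ satisfies~(b).

The claim also gives $f_\theta\ge\omega-9\theta/2$ throughout the phase.
Every step that is not returned lowers $f_\theta$ by more than
$\theta\delta^2/2$. The phase therefore has at most $41/\delta^2$ such steps.
At its end $x$ minimizes $g_\theta(x)$, and comparison with a minimizer of $w$
in~\eqref{eq:sandwich} yields
\[
 w\tp x\le\frac{1+3\theta}{1-3\theta}\,\omega\le\omega+8\theta.
\]
This is~\eqref{eq:phase} for the next phase. Distinct values of $w$ on $X$
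differ by at least $1/(ED^2)$, so the point returned after the last phase
minimizes $w$.

There are $O(\delta^{-2}\log(2ED))$ pivots in total. The visited points lie
in $\{y\in X:w\tp y\le3\}$, so they and the vectors $g$ have uniformly
polynomial encoding length. By~\eqref{eq:growth}, each pivot adds only
polynomially many bits to $p$. The time bound follows.
\end{proof}

\section{Subspace chains and scaling}\label{sec:chain}
Let $\Gamma$ be an additive subgroup of $\ker A$ and let $N$ be a positive
integer. A point $a\ge0$ is \emph{$N$-stable for $\Gamma$} if there is no
$z\in\Gamma$ with
\[
 a+Nz\ge0,\qquad c\tp z<0.
\]
The main step of the proof is to optimize from a stable point.

\begin{proposition}[Optimization from a stable point]\label{prop:stable}
Let $c$ satisfy~\eqref{eq:positive}, let $a$ be $N$-stable for $\Gamma$, and
let $X\subseteq a+\Gamma$ be a $D$-discrete set containing $a$. Given
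$A,c,a,N,D$ and an augmentation oracle for $X$, we can minimize $c$ over $X$
in time polynomial in $N$, $\log D$, and the encoding lengths of $A,c,a$.
\end{proposition}

If $a=0$, then $a$ is optimal. So assume $c\tp a>0$. The point $a$ stays
fixed until Section~\ref{sec:scaling}, and we put
\[
 \varepsilon=\frac1{N(n+1)^3}.
\]

\subsection{Slices and dual weights}\label{sec:slices}
For a subspace $S\subseteq\ker A$, the \emph{slice}
\[
 C(S)=\{y\in a+S:y\ge0,\ c\tp y\le c\tp a\}
\]
is a polytope containing $a$. Define its range vector $r(S)\ge0$ and its
height $h(S)\ge0$ by
\[
 r_e(S)=\max_{y\in C(S)}y_e\quad(e=1,\dots,n),\qquad
 h(S)=c\tp a-\min_{y\in C(S)}c\tp y.
\]
Both are nondecreasing in $S$, and $h(\{0\})=0$.

\begin{lemma}[Dual weights]\label{lem:dual}
Given $S$ and a rational $\eta>0$, we can compute in polynomial time vectors
$p(S)\ge0$ and $v(S)>0$, both aligned with $c$ on $S$, such that
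\begin{gather}
 p(S)-c\in S^\perp,\qquad p(S)\tp a=h(S),\label{eq:p}\\
 v(S)\tp a\le n+1,\qquad
 v_e(S)\ge\max\Bigl\{\frac1{r_e(S)+\eta},\ \frac{c_e}{c\tp a}\Bigr\}
 \quad(e=1,\dots,n).\label{eq:v}
\end{gather}
\end{lemma}
\begin{proof}
The dual of $\min\{c\tp y:y\in a+S,\ y\ge0\}$ is
$\max\{s\tp a:s\in S^\perp,\ s\le c\}$. For a dual optimum $s$, put
$p(S)=c-s$.

Let $\chi^e$ be the $e$th unit vector. The dual of the LP defining $r_e(S)$
is
\[
 \min\{u\tp a:u=s+\lambda c,\ s\in S^\perp,\ \lambda\ge0,\ u\ge\chi^e\}.
\]
Let $u^e$ be an optimal solution, so that $(u^e)\tp a=r_e(S)$, and put
\[
 v(S)=\frac c{c\tp a}+\sum_{e=1}^n\frac{u^e}{r_e(S)+\eta}.
\]
All $n+1$ terms are nonnegative, and each has inner product at most one with
$a$. The first term makes the total coefficient of $c$ positive.
\end{proof}

\subsection{Rounding in a slice}\label{sec:rounding}
Let $\sigma\in\Q^n_{\ge0}$. A vector $z$ is \emph{$\sigma$-small modulo} a
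subspace $T$ if $|z-t|\le\sigma$ for some $t\in T$. A subspace is
\emph{$\sigma$-fine} if it has an ordered basis of rational vectors
$z^1,\dots,z^s\in\Gamma$ in which each $z^j$ is $\sigma$-small modulo
$\spn(z^1,\dots,z^{j-1})$. The zero subspace is always fine, and fineness is
preserved when $\sigma$ increases.

\begin{lemma}[Rounding]\label{lem:round}
Let $S\subseteq\ker A$ be $\sigma$-fine, with a given basis as above.
\begin{enumerate}[label=(\alph*)]
\item For rational $u\in S$, we can compute in polynomial time
$z\in\Gamma\cap S$ with $|z-u|\le n\sigma/2$.
\item If $\sigma=\varepsilon r(S)$, we can compute in polynomial time
$z\in\Gamma\cap S$ with
\[
 a+Nz\ge0,\qquad Nc\tp z\le-\frac{h(S)}{2(n+1)}.
\]
\end{enumerate}
These statements do not require $a$ to be stable.
\end{lemma}
\begin{proof}
(a) By linear programming, find
$\tilde z^j\in z^j+\spn(z^1,\dots,z^{j-1})$ with $|\tilde z^j|\le\sigma$.
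These vectors form a basis of $S$. For $j=s,\dots,1$, subtract from $u$ the
integer multiple of $z^j$ that brings its coefficient on $\tilde z^j$ into
$[-1/2,1/2]$. This does not change the coefficients with larger index. Let
$z$ be the total vector subtracted.

(b) Write $r=r(S)$, $h=h(S)$, and $p=p(S)$. Let $\bar y$ be the average of
$n+1$ points of $C(S)$, namely a maximizer of each coordinate and a minimizer
of $c$. Then
\[
 \bar y\ge\frac r{n+1},\qquad c\tp\bar y\le c\tp a-\frac h{n+1}.
\]
Apply (a) to $u=(\bar y-a)/N$. We obtain $a+Nz=\bar y+\xi$, where $\xi\in S$
and
\[
 |\xi|\le\frac{Nn\varepsilon}2\,r\le\frac r{2n(n+1)}.
\]
Thus $a+Nz\ge0$. For $y\in C(S)$, equation~\eqref{eq:p} gives
$p\tp y=h+c\tp(y-a)\le h$. As $p$ and $y$ are nonnegative, $p_er_e\le h$ for
every $e$. Hence $|c\tp\xi|=|p\tp\xi|\le h/(2(n+1))$, and the cost bound
follows.
\end{proof}

For our stable point $a$, part (b) has the following consequence:
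\begin{equation}\label{eq:notfine}
 h(S)>0\quad\Longrightarrow\quad S\text{ is not }\varepsilon r(S)\text{-fine}.
\end{equation}

\subsection{Growing the chain}\label{sec:grow}
Let $Z\subseteq\Gamma$ be the set of differences of two points of
\[
 \{y\in X:c\tp y\le3(n+1)^2c\tp a\}.
\]
The algorithm maintains subspaces
$\ker A=S_0\supseteq S_1\supseteq\dots\supseteq S_n$ such that
\begin{equation}\label{eq:invariant}
 S_j\text{ is }\varepsilon r(S_{j-1})\text{-fine, with a basis taken from }Z
 \qquad(j=1,\dots,n).
\end{equation}
Initially $S_1=\dots=S_n=\{0\}$.

\paragraph{The choice of $\eta$.}
All vectors of $Z$ have polynomial encoding length. The same is then true,
uniformly over all possible chains, for the bases of the $S_j$ and for the
vectors $r(S_j)$. Hence for $z\in Z$ and $1\le i\le n$, the LP
\[
 \min\{\tau\ge0:|z-t|\le\varepsilon r(S_{i-1})+\tau\one,\ t\in S_i\}
\]
has an optimal value of uniformly polynomial encoding length. Fix a rational
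$\eta>0$ of polynomial encoding length that is smaller than every positive
number of that length. For $z\in Z$ we obtain
\begin{equation}\label{eq:eta}
\begin{split}
 &z\text{ is }\varepsilon(r(S_{i-1})+\eta\one)\text{-small modulo }S_i\\
 &\qquad\Longrightarrow\quad
 z\text{ is }\varepsilon r(S_{i-1})\text{-small modulo }S_i.
\end{split}
\end{equation}
We use this $\eta$ in Lemma~\ref{lem:dual}.

\paragraph{A round.}
The algorithm repeats the following steps.
\begin{enumerate}[label=\arabic*.]
\item Let $k$ be the least index with $h(S_k)=0$. If $k=0$, return $a$.
\item Compute the objectives
\[
 w^j=\frac{v(S_0)+\dots+v(S_{j-1})}{(n+1)^2}\qquad(j=1,\dots,k),
\]
and set $x=a$ and $p=p(S_k)$.
\item For $j=k,\dots,1$, call the local solver on $(x,p)$ with subspace
$S_j$, objective $w^j$, and $\delta=\varepsilon/(n+1)^2$.
\begin{enumerate}[label=(\alph*)]
\item If it returns a minimizer of $w^j$, let $x$ be this point and set
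$p=w^j$.
\item If it returns a vector $z$, let $i$ be the least index with
$z\notin S_i$. Append $z$ to the basis of $S_i$ and start a new round.
\end{enumerate}
\item Return $x$.
\end{enumerate}

\begin{lemma}[Valid calls]\label{lem:valid}
If~\eqref{eq:invariant} holds at the start of a round, then $k$ exists and
every call in Step~3 meets the hypotheses of Proposition~\ref{prop:local}.
A point returned in Step~1 or Step~4 minimizes $c$ over $X$.
\end{lemma}
\begin{proof}
If $h(S_{j-1})>0$, then~\eqref{eq:notfine} and~\eqref{eq:invariant} give
$S_j\ne S_{j-1}$. So if $S_0,\dots,S_{n-1}$ all have positive height, then
$S_n=\{0\}$, which has height zero. Thus $k$ exists. If $k=0$, then $a$ is
optimal even among the nonnegative real points of $a+\ker A$.

Each summand of $w^j$ is aligned with $c$ on a subspace containing $S_{j-1}$.
Together with~\eqref{eq:v} and $j\le n$, this shows that
\begin{equation}\label{eq:weights}
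 w^j\text{ is aligned with }c\text{ on }S_{j-1},\qquad
 0<w^1\le\dots\le w^k,\qquad (w^j)\tp a\le1.
\end{equation}

In the first call, $p=p(S_k)\ge0$ and $p\tp a=h(S_k)=0$. So $a$ minimizes $p$
over $X$. Both $p$ and $w^k$ are aligned with $c$ on $S_k$, and
$(w^k)\tp a\le1$.

In a call with $j<k$, the point $x$ minimizes $p=w^{j+1}$. Both $w^{j+1}$ and
$w^j$ are aligned with $c$ on $S_j$. Since $a\in X$,
\[
 (w^j)\tp x\le(w^{j+1})\tp x\le(w^{j+1})\tp a\le1.
\]

Finally, the point of Step~4 minimizes $w^1$. This vector is aligned with $c$
on $\ker A$, and $X\subseteq a+\ker A$. Hence the point minimizes $c$.
\end{proof}

\begin{lemma}[Monotone progress]\label{lem:progress}
Step~3(b) preserves the inclusions of the chain and~\eqref{eq:invariant}, and
increases $\sum_{j=1}^n\dim S_j$ by one.
\end{lemma}
\begin{proof}
Suppose that the call with index $j$ returns $z$. By~\eqref{eq:v} we have
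$w^j\ge c/((n+1)^2c\tp a)$, so $z\in Z$. As $z\in S_0\setminus S_j$, the index
$i$ satisfies $1\le i\le j$, and $z\in S_{i-1}\setminus S_i$. Thus appending
$z$ raises $\dim S_i$ by one and keeps $S_i\subseteq S_{i-1}$.

There is $t\in S_j\subseteq S_i$ with $w^j_e|z_e-t_e|\le\delta$ for all $e$.
Since $v(S_{i-1})$ occurs in the sum defining $w^j$, inequality~\eqref{eq:v}
gives
\[
 |z_e-t_e|\le\frac{(n+1)^2\delta}{v_e(S_{i-1})}
 \le\varepsilon\,(r_e(S_{i-1})+\eta).
\]
By~\eqref{eq:eta}, $z$ is $\varepsilon r(S_{i-1})$-small modulo $S_i$. So the
enlarged $S_i$ satisfies~\eqref{eq:invariant}. The only other condition
affected is the one on $S_{i+1}$, when $i<n$. It still holds because $r(S_i)$
has not decreased.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
By Lemma~\ref{lem:progress} there are at most $n^2+1$ rounds, and by
Lemma~\ref{lem:valid} the last one returns a minimizer. A round solves
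polynomially many LPs and calls the local solver at most $n$ times, with
$1/\delta=N(n+1)^5$. The bases of the $S_j$ and the number $\eta$ have
uniformly polynomial encoding length. So do $p(S_k)$ and the $w^j$, which are
computed afresh from them in each round. Every starting point satisfies
$(w^j)\tp x\le1$ and thus also has polynomial encoding length. The time bound
now follows from Proposition~\ref{prop:local}.
\end{proof}

\subsection{Scaling and complexity}\label{sec:scaling}
We now prove Theorem~\ref{thm:main}. By Section~\ref{sec:tools}, we may
assume~\eqref{eq:positive} and a known point $x^0\in F$. For $q=1,2,4,\dots$
let
\[
 F_q=\{y\in x^0+q\Lambda:y\ge0\}
 =\{y\in F:y_I\equiv x^0_I\pmod q\}.
\]
This set is a union of fibers, and $F_1=F$. Let $X_q$ be its set of basic
points. Then $X_q$ is $D$-discrete, and a minimizer of $c$ over $X_q$ also
minimizes $c$ over $F_q$.

\paragraph{An oracle for $X_q$.}
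Given $x\in X_q$ and $g>0$, let $x'$ be $x/q$ with the coordinates in $I$
rounded down. For $z\in\Lambda$, the conditions $x'+z\ge0$ and $x+qz\ge0$ are
equivalent. Query the oracle for $A$ with $(x',g)$. If it finds no vector,
then $x$ minimizes $g$ over $F_q$. If it returns $z$, then $x+qz$ is a better
point of $F_q$, and one LP turns it into a better point of $X_q$. Since
$0\le x'\le x$, the query is the same as asking to improve $x$ within
$\{y\in F:y\ge x-x'\}$. This gives the last assertion of the theorem.

\paragraph{The outer loop.}
Let $q_0$ be the least of the numbers $1,2,4,\dots$ that exceeds $c\tp x^0$.
By~\eqref{eq:positive}, each $y\ge0$ with $c\tp y\le c\tp x^0$ has all its
coordinates in $[0,q_0)$. If such a $y$ lies in $F_{q_0}$, then $y_I=x^0_I$.
So one LP over the fiber of $x^0$ minimizes $c$ over $X_{q_0}$.

Suppose that $a$ minimizes $c$ over $X_{2q}$. If $z\in q\Lambda$ and
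$a+2z\ge0$, then $a+2z\in F_{2q}$, and so $c\tp z\ge0$. Thus $a\in X_q$ is
$2$-stable for $\Gamma=q\Lambda$, and Proposition~\ref{prop:stable} minimizes
$c$ over $X_q$. After $\log_2q_0$ such stages we have a basic optimum
of~\eqref{eq:problem}.

Each stage starts from a basic point of cost at most $c\tp x^0$. Its encoding
length is bounded by one polynomial in $L$, independently of the stage.
Each stage therefore takes time $\poly(L)$, and Theorem~\ref{thm:main} is
proved.\qed

\section{Consequences for pure integer programs}\label{sec:consequences}

\subsection{Equivalent problems}
Let $\mathcal C$ be a class of systems $Ax=b$, $\ell\le x\le u$ with integer
data, closed under raising $\ell$ and lowering $u$. In each of the following
problems the input contains a system from $\mathcal C$ and a point $x$ of its
set $X$ of integer solutions.
\begin{enumerate}[label=(\Alph*)]
\item \emph{Optimization.} Given $g$, minimize $g$ over $X$.
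\item \emph{Augmentation.} Given $g$, find $y\in X$ with $g\tp y<g\tp x$, or
report that there is none.
\item \emph{Optimality testing.} Given $g$, decide whether $x$ minimizes $g$
over $X$.
\item \emph{Primal separation.} Given $y\in\Q^n$, find an inequality that is
valid for $X$, tight at $x$, and violated by $y$, or report that there is none.
\end{enumerate}

\begin{corollary}\label{cor:equiv}
On $\mathcal C$, problems \textup{(A)--(D)} are equivalent under
deterministic polynomial-time Turing reductions.
\end{corollary}
\begin{proof}
An algorithm for (A) solves (B), and one for (B) solves (C). To solve (A)
using (B), rewrite the system in the nonnegative variables $x-\ell$ and $u-x$.
Raising their lower bounds tightens $\ell$ and $u$, so Theorem~\ref{thm:main}
applies.

To solve (B) using (C), suppose that $x$ is not optimal. For each $e$ in
turn, use binary search to raise $\ell_e$ to the largest integer at most $x_e$
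for which $x$ remains nonoptimal. Then lower $u_e$ to the smallest such integer
at least $x_e$. Let $y$ be any better point in the final box. If $\ell_e<x_e$,
then $y_e=\ell_e$, since otherwise $\ell_e$ could have been raised further.
Likewise $u_e>x_e$ implies $y_e=u_e$. In the remaining case $y_e=x_e$. So $y$
can be read off the final bounds.

For (D), let $T$ be the cone generated by $X-x$, and let
$T^*=\{g:g\tp z\ge0\text{ for all }z\in T\}$. Both cones are described by
inequalities of polynomial encoding length each. Problem (D) is separation
for $T$, and (B) is separation for $T^*$. By tool~(ii), an algorithm for (D)
lets us minimize $g$ over $T\cap[-1,1]^n$, which solves (C). An algorithm for
(B) lets us minimize $g\tp(y-x)$ over $g\in T^*\cap[-1,1]^n$, which solves (D).
\end{proof}

\subsection{The number of oracle calls}
Proximity and objective compression remove the dependence on $b$ and $c$.
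The same combination was used for Graver-best oracles in~\cite{KLO18}.

\begin{corollary}\label{cor:calls}
A pure program~\eqref{eq:problem} can be solved in polynomial time with a
number of calls to the augmentation oracle for $A$ that is polynomial in the
encoding length of $A$ alone.
\end{corollary}
\begin{proof}
By Section~\ref{sec:tools}, it suffices to treat a program with a known point
$x^0\in F$ whose relaxation has an optimum $y$. Compute a decomposition
$y-x^0=\sum_{j\le n}\lambda_jd^j$ into circuits, where $\lambda_j\ge0$ and the
$d^j\in\Lambda$ lie in the orthant of $y-x^0$ and satisfy
$\norm{d^j}_\infty\le D$. The integer point
$a=x^0+\sum_j\lfloor\lambda_j\rfloor d^j$ lies coordinatewise between $x^0$
and $y$. It is feasible and within $\ell_\infty$ distance $nD$ of $y$.

By tool~(iii), some optimum satisfies $x\ge\ell:=\max(a-2nD\one,0)$.
Translate the program by $\ell$. Its new right-hand side is $A(a-\ell)$, where
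$0\le a-\ell\le2nD\one$. For this program, the number $R$ of~\eqref{eq:R} has
encoding length polynomial in that of $A$. Apply tool~(iv) with $T=2R+1$ to
obtain $\bar c$.

The recession cone is generated by integer vectors of $\ell_1$ norm at most
$nD\le R$, so $\bar c$ is bounded below on the program. Minimize it by
Theorem~\ref{thm:main}, starting from $a-\ell$. This input has length
polynomial in that of $A$. By Section~\ref{sec:positive}, the output and some
optimum for $c$ both have $\ell_1$ norm at most $R$. The vectors $c$ and
$\bar c$ compare these two points in the same way, so the output is optimal
for $c$.
\end{proof}

\subsection{An oracle for a single program}
Proposition~\ref{prop:stable} queries only the set $X$. Other right-hand sides
were needed only to produce a stable point, and lattice reduction can do that
instead.

\begin{lemma}[Stable points from short vectors]\label{lem:svp}
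Let the program be pure, assume~\eqref{eq:positive}, and let $x^0\in F$ be
given. With polynomially many calls to a $\gamma$-approximation for shortest
vectors, on lattices of rank at most $n$, and polynomial additional time, we
can find $a\in F$ that is $N$-stable for $\Lambda$, where
$N=\lceil\gamma n(n+1)^3\rceil$.
\end{lemma}
\begin{proof}
We maintain a point $a\in F$ and a subspace $S$, initially $x^0$ and $\ker A$.
The notation of Section~\ref{sec:slices} refers to the current $a$. Call
$z\in\Lambda$ \emph{relevant} if $c\tp z<0$ and $y+Nz\ge0$ for some
$y\in C(S)$. The invariant is that $S$ contains all relevant vectors. It
implies that $y$ and $y+Nz$ both lie in $C(S)$, so
\begin{equation}\label{eq:relevant}
 |z|\le r(S)/N\qquad\text{for every relevant }z.
\end{equation}
Every update below shrinks $C(S)$ or leaves it unchanged, so no new vector
ever becomes relevant.

If $h(S)=0$, stop. A vector violating the stability of $a$ would be relevant,
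and would give a point of $C(S)$ cheaper than $a$. Otherwise write $r=r(S)$
and intersect $S$ with the hyperplanes $z_e=0$ for which $r_e=0$. This leaves
$C(S)$ unchanged and keeps the invariant, by~\eqref{eq:relevant}. Equip $S$
with the Euclidean norm $(\sum_{e:r_e>0}z_e^2/r_e^2)^{1/2}$, and put
$\varepsilon_1=(n+1)^{-3}$.

Starting from $T=\{0\}$, repeat the following while $T\ne S$. Approximate a
shortest nonzero vector in the projection of $\Lambda\cap S$ orthogonal to
$T$. If its length exceeds $\varepsilon_1$, leave the loop. Otherwise lift it
to a vector $z\in\Lambda\cap S$, which is $\varepsilon_1r$-small modulo $T$.
By Lemma~\ref{lem:round}(a) we can choose the lift with
$|z|\le(1+n/2)\varepsilon_1r\le r$. Append $z$ to the basis of $T$.

If the loop ends with $T\ne S$, every vector of $\Lambda\cap S$ outside $T$
has length greater than $\varepsilon_1/\gamma\ge n/N$.
By~\eqref{eq:relevant}, none of them is relevant. Replace $S$ by $T$ and
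start again.

If it ends with $T=S$, then $S$ is $\varepsilon_1r$-fine.
Lemma~\ref{lem:round}(b), with $1$ in place of $N$, gives an integer point of
$C(S)$ that is cheaper than $a$ by at least $h(S)/(2n+2)$. Replace $a$ by this
point and start again.

The first case occurs at most $n$ times. The second requires $h(S)\ge1$,
because costs are integral, and multiplies $h(S)$ by at most $1-1/(2n+2)$.
The height never increases and is initially at most $c\tp x^0$. So there are
polynomially many iterations. At all times, $S$ is the intersection of
coordinate hyperplanes with $\ker A$ or with a span of integer vectors whose
entries are at most $c\tp x^0$ in absolute value. All encoding lengths are
therefore polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
The preprocessing of Section~\ref{sec:positive} makes no oracle calls. Compute
$a$ by Lemma~\ref{lem:svp}, and apply Proposition~\ref{prop:stable} with
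$\Gamma=\Lambda$ and $X=F$. This takes time $\poly(L,\gamma)$ and queries the
augmentation oracle only at points of $F$. Tool~(v) with
$k=\lceil\sqrt n\,\rceil+1$ achieves $\gamma=2^{O(\sqrt n\log n)}$ in time
$2^{O(\sqrt n\log n)}\poly(L)$ per call, which gives the first bound.
\end{proof}

\section{Discussion}\label{sec:discussion}
We have not decided whether an oracle for one fixed feasible set suffices for
polynomial time. By Proposition~\ref{prop:stable}, this is equivalent to
finding, with that oracle, an $N$-stable point for some polynomial $N$. One
could run the algorithm from an arbitrary point and move that point whenever
Lemma~\ref{lem:round}(b) applies. The slices would then change, short vectors
could cease to be short, and Lemma~\ref{lem:progress} would no longer bound
the number of restarts. On the other hand, Theorem~\ref{thm:single} shows that
a negative answer for pure programs would rule out every deterministic
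polynomial-time algorithm approximating shortest vectors within a polynomial
factor.

The reduction queries the oracle with auxiliary objectives, and its iterates
need not improve $c$ within a stage. It therefore says nothing about an
oracle, or a test set, for one fixed cost vector. We have also made no attempt
to reduce the degree of the polynomial. It would be useful to know how close
the ordinary oracle can come to the number of calls needed with directed
augmentation.

\paragraph{AI methodology.}
The results and the text were produced by Claude, an AI system. The proofs
have not been refereed or checked in a proof assistant.

\end{document}
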